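\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}

\renewcommand\L{\mathrm{L}}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\X{\mathbf{X}}
\newcommand\di{\mathrm d}
\newcommand\e{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\vphi{\varphi}
\newcommand\bzeta{\boldsymbol{\zeta}}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cS{\mathcal S}
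\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\Hac{\mathcal H_{\mathrm{ac}}}
\newcommand\Pac{P_{\mathrm{ac}}}
\newcommand\loc{\mathrm{loc}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\scal}[1]{\langle #1 \rangle}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}

\begin{document}

\title[Ergodicity and absence of ballistic transport]
{Ergodicity and absence of ballistic transport for Schr\"odinger operators with Poisson random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger operator with a nonnegative Poisson random potential has no ballistic transport, in every dimension, at every density and at all energies: almost surely the mean square displacement is $o(t^2)$. We also prove that the dynamics is ergodic and weakly mixing on the absolutely continuous subspace, where the time average of every homogeneous observable is a nonrandom function of the energy. Absence of ballistic transport and ergodicity are obtained as well for the Anderson model on $\Z^d$ with an arbitrary nondegenerate single-site distribution.
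\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}

An electron in a perfect crystal moves ballistically: its distance from the starting point grows linearly in time \cite{AK}. The theory of electrical resistance rests on the belief that any positive concentration of impurities destroys this motion. The simplest model of identical impurities at random positions is the \emph{Poisson Hamiltonian}
\beq\label{PoissonH}
H=-\Delta+V \quad\text{on}\quad \L^2(\R^d),\qquad V(x)=V_{\mathrm{per}}(x)+\sum_{\zeta\in\X}u(x-\zeta),
\eeq
where $\X$ is a Poisson process on $\R^d$ with density $\varrho>0$, $u$ is the potential of one impurity, and $V_{\mathrm{per}}$ is a periodic background, possibly zero.

What is known about the long time behavior of this model comes from localization. Stolz \cite{Sto} proved localization at all energies for $d=1$. Germinet, Hislop and Klein \cite{GHK}, building on the work of Bourgain and Kenig \cite{BK}, proved exponential and dynamical localization at the bottom of the spectrum in all dimensions; see also \cite{GK}, and \cite{LLZ} for Bernoulli potentials on the lattice. For $d\ge3$ localization is expected to fail at higher energies, where the motion should be diffusive (cf.\ \cite{Si3}). Diffusion has been derived for related models at weak coupling, up to times limited by a power of the coupling constant \cite{ESY,BDH}.

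At fixed disorder and as $t\to\infty$, the general upper bound on the mean square displacement is the ballistic bound $Ct^2$ \cite{RaS}. Simon \cite{Si2} improved it to $o(t^2)$ when the spectrum is pure point. Two recent preprints on the lattice Anderson model with uniformly distributed potential assert pure point spectrum for $d=2$ \cite{O2}, and absolutely continuous spectrum at weak disorder for $d\ge3$ \cite{O1}; we do not use them. Absolutely continuous spectrum is compatible with ballistic motion, even in the presence of disorder: the Anderson model on a tree is ballistic in that regime \cite{Kl,AW}. We know of no earlier result that excludes ballistic motion at all energies for a Poisson or Anderson Hamiltonian with $d\ge3$ and arbitrary disorder.

In this article we exclude it, with no assumption on the spectral type. We deduce this from a stronger statement about extended states, the quantum counterpart of Boltzmann's ergodic hypothesis for the Lorentz gas: on the absolutely continuous subspace, the energy is the only conserved homogeneous quantity.

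\subsection{Main results}

Throughout, $d\ge1$, the single-site potential $u$ is a nonnegative, nonzero $\L^\infty$-function with compact support, and $V_{\mathrm{per}}$ is bounded and $\Z^d$-periodic. After adding a constant we may assume $V_{\mathrm{per}}\ge0$.

We fix some notation. $\Lambda_r(y)$ is the box of side $r$ centered at $y$, $\Lambda_r=\Lambda_r(0)$, and $\chi_y$ is the characteristic function of $\Lambda_1(y)$, $y\in\Z^d$. We set $u_\zeta=u(\cdot-\zeta)$, $U_yf=f(\cdot-y)$, and $w(x)=(1+\abs{x}^2)^{-d/2}$. The trace and Hilbert--Schmidt norms are $\norm{\cdot}_1$ and $\norm{\cdot}_2$. Inner products are antilinear in the first argument. $Q(H)$ is the form domain of $H$, and $\Pac$ is the projection onto its absolutely continuous subspace $\Hac$.

Our first result holds at all energies and all densities.

\begin{theorem}\label{thmballistic}
Let $H$ be a Poisson Hamiltonian on $\L^2(\R^d)$ with density $\varrho>0$. With probability one,
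\beq\label{noballistic}
\lim_{\abs{t}\to\infty}\frac1{t^2}\norm{\abs{x}\e^{-itH}\psi}^2=0
\quad\text{for all $\psi\in Q(H)$ with $\abs{x}\psi\in\L^2(\R^d)$}.
\eeq
For $\psi\in C_c^\infty(\R^d)$ the limit also holds in expectation.
\end{theorem}

An \emph{observable} is a measurable, essentially bounded family $B=(B_V)$ of operators on $\L^2(\R^d)$, indexed by the potential, such that $B_{V(\cdot-y)}=U_yB_VU_y^*$ for all $y\in\Z^d$. Examples are $f(-i\nabla)$ and $f(V(x))$ for bounded Borel functions $f$. The trace per unit volume is $\tau(B)=\E\tr(\chi_0B\chi_0)$. Let $\mu(J)=\tau(\chi_J(H)\Pac)$ be the density of states measure of the absolutely continuous part of $H$. The \emph{microcanonical average} of $B$ is the nonrandom function $\beta_B\in\L^\infty(\mu)$ defined by
\beq\label{micro}
\tau\left(B\chi_J(H)\Pac\right)=\int_J\beta_B\,\di\mu\quad\text{for all bounded Borel sets $J\subset\R$}.
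\eeq

\begin{theorem}\label{thmergodic}
Let $H$ be a Poisson Hamiltonian on $\L^2(\R^d)$ with density $\varrho>0$, and let $B$ be an observable.

\noindent\emph{\textbf{(i)}} With probability one,
\beq\label{ergodic}
\lim_{\abs{T}\to\infty}\frac1T\int_0^T\e^{itH}B\e^{-itH}\psi\,\di t=\beta_B(H)\psi\quad\text{for all $\psi\in\Hac$}.
\eeq
In particular, if $B$ commutes with $H$, then $B\Pac=\beta_B(H)\Pac$.

\noindent\emph{\textbf{(ii)}} If $g\in\L^2(\R^d)$ and $\psi_t=\e^{-itH}\Pac g$, then
\beq\label{mixing}
\lim_{T\to\infty}\frac1T\int_0^T\big|\E\scal{\psi_t,B\psi_t}-\E\scal{\psi_0,\beta_B(H)\psi_0}\big|\,\di t=0.
\eeq
\end{theorem}

Thus an extended state forgets everything about its initial condition except its energy distribution. For instance, its time averaged momentum distribution depends neither on its initial direction nor on the sample, except through that energy distribution.

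The same ideas apply to the Anderson model, with Bernoulli potentials included.

\begin{theorem}\label{thmlattice}
Let $H=-\Delta+V$ on $\ell^2(\Z^d)$, where the $V(x)$ are independent identically distributed real random variables that are not almost surely constant. Then, with probability one, \eqref{noballistic} holds for all $\psi$ with $\abs{x}\psi\in\ell^2(\Z^d)$. Moreover, Theorem~\ref{thmergodic}(i) holds.
\end{theorem}

Theorems~\ref{thmballistic} and \ref{thmergodic} extend to many other point processes; see Remark~\ref{remgibbs}. The proof of Theorem~\ref{thmballistic} shows that the spectral measure of the velocity with respect to $[H,\cdot\,]$ has no atom at frequency zero, i.e., that the Drude weight vanishes (cf.\ \cite{KM}).

We stress what is not proved. We obtain no rate in \eqref{noballistic}, so the conjectured diffusive bound is not reached. We also do not show that the Poisson Hamiltonian has absolutely continuous spectrum. Theorem~\ref{thmergodic} describes that spectrum wherever it exists, while Theorem~\ref{thmballistic} is unconditional.

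The proof has four steps.
\begin{enumerate}
\item By von Neumann's ergodic theorem, the forward and backward time averages of an observable coincide for almost every configuration. For a Poisson process this remains true after finitely many impurities are inserted. Hence the time average commutes with the scattering operator of the inserted impurities.
\item We show that these scattering operators act irreducibly at almost every energy. The coupling constant of an impurity cannot be made small, but we can put $n$ impurities at one place. The scattering amplitude is of bounded type as a function of the coupling in a half plane, so its values at the integers determine its Born series.
\item The first Born term is not enough, because $\hat u$ may have zeros. We recover the product of two generalized eigenfunctions from the second Born term, by a high frequency limit. This completes the proof of Theorem~\ref{thmergodic}. Since the velocity is odd under time reversal, its time average vanishes on $\Hac$.
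\item A dimension count shows that singular spectrum carries no ballistic transport, for any stationary potential.
\end{enumerate}

Several ingredients have known sources. The principle that persistent transport forces absence of reflection, which randomness forbids, is that of Kotani's theory in one dimension \cite{Ko}. Local perturbations were used by Jak\v si\'c and Last \cite{JL} to study the spectral structure of Anderson-type Hamiltonians. Step (2) uses a theorem of Carlson type, and step (3) uses defect measures \cite{Ge,Ta}. The fact behind step (4), that a singular spectral measure generates only $o(t)$ dimensions in time $t$, is familiar from the theory of trace class perturbations \cite{Vo}. Theorem~\ref{thmergodic} is related in spirit to the quantum ergodicity theorem of Anantharaman and Sabri \cite{AS} for large tree-like graphs.

Section~\ref{sectpre} collects the probabilistic setting and the ergodic theorem for observables. Steps (1), (2)--(3) and (4) are carried out in Sections~\ref{sectscat}, \ref{sectirr} and \ref{sectsing}, respectively. The theorems are proved in Section~\ref{sectEND}.

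\section{Preliminaries}\label{sectpre}

\subsection{Insertion of impurities}

Let $\cV$ be the set of nonnegative, locally bounded potentials on $\R^d$, with the $\sigma$-algebra generated by their integrals over boxes. For $V\in\cV$ the operator $H=-\Delta+V$ is essentially self-adjoint on $C_c^\infty(\R^d)$. We write $\P$ for the law of the potential in \eqref{PoissonH}. It is invariant and ergodic under translations by $\Z^d$. Given $\bzeta=(\zeta_1,\dots,\zeta_n)\in\R^{dn}$, we set $W_{\bzeta}=\sum_{j=1}^nu_{\zeta_j}$.

\begin{lemma}\label{leminsert}
Let $N\subset\cV$ with $\P(N)=0$. For $\P$-a.e.\ $V$ and every $n\in\N$ we have $V+W_{\bzeta}\notin N$ for Lebesgue-a.e.\ $\bzeta\in\R^{dn}$.
\end{lemma}

\begin{proof}
By the Mecke formula \cite[Theorem~4.1]{LP}, for every box $\Lambda$,
\[
\varrho\int_\Lambda\P\{V+u_\zeta\in N\}\,\di\zeta=\E\{\#(\X\cap\Lambda)\,\chi_N(V)\}=0 .
\]
Thus $\{V;\ V+u_\zeta\in N\}$ is a null set for a.e.\ $\zeta$. Now iterate and use Fubini's theorem.
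\end{proof}

\begin{remark}\label{remgibbs}
We use only the invariance and ergodicity of $\P$, Lemma~\ref{leminsert}, and, for the last sentence of Theorem~\ref{thmballistic}, the bound $\E\int\chi_0V<\infty$. Hence Theorems~\ref{thmballistic} and \ref{thmergodic} hold for every $\Z^d$-ergodic point process of finite intensity that is insertion tolerant in the sense of \cite{HS}. This includes ergodic Gibbs processes of finite intensity with strictly positive conditional intensity. No mixing is needed.
\end{remark}

\subsection{Deterministic estimates}

For $V\in\cV$ the kernels of $\e^{-H}$ and of $R_0:=(H+1)^{-1}$ are nonnegative and dominated by the corresponding kernels for $V=0$ (e.g., \cite{Si1}). Moreover $\norm{\nabla\psi}\le\|H^{1/2}\psi\|$ for $\psi\in Q(H)$.

\begin{lemma}\label{lemtrace}
For every bounded interval $I$ there is a constant $C_I$, independent of $V\in\cV$ and $y\in\Z^d$, such that
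\[
\norm{w\chi_I(H)}_2+\norm{\chi_y\chi_I(H)}_1+\norm{\chi_y\nabla\chi_I(H)}_1\le C_I.
\]
\end{lemma}

\begin{proof}
By the heat kernel bound, $w\e^{-H}$, $\chi_y\e^{-H}\e^{\abs{x-y}}$ and $\e^{-\abs{x-y}}\e^{-H}$ have uniformly bounded Hilbert--Schmidt norms. This bounds the first two terms. Since $V\ge0$, integration by parts against a cutoff function gives
\[
\norm{\chi_y\nabla\psi}^2\le C\left(\|\chi_{\Lambda_3(y)}\psi\|^2+\|\chi_{\Lambda_3(y)}H\psi\|^2\right)
\]
for $\psi$ in the domain of $H$. The bound on the third term follows from this and the bound on the second.
\end{proof}

Let $v=-2i\partial_1$ be the first component of the velocity. If $\psi\in Q(H)$ and $x_1\psi\in\L^2$, then $x_1\e^{-itH}\psi\in\L^2$ and (cf.\ \cite{RaS})
\beq\label{position}
\e^{itH}x_1\e^{-itH}\psi=x_1\psi+\int_0^t\e^{isH}v\e^{-isH}\psi\,\di s,\qquad
\norm{v\e^{-isH}\psi}\le2\|H^{1/2}\psi\|.
\eeq
To see this, differentiate $\e^{itH}f\e^{-itH}\psi$ for $f=x_1(1+\eps^2x_1^2)^{-1/2}$, using
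\beq\label{commutator}
i[H,f]=-i(2\nabla f\cdot\nabla+\Delta f),
\eeq
and let $\eps\to0$.

\subsection{Time averages of observables}

The observables, modulo null sets, form a von Neumann algebra $\cM$, which contains the bounded Borel functions of $H$ and the projection $\Pac$ (see \cite{CL} for measurability). The functional $\tau$ is a faithful normal trace on $\cM$, and it is semifinite by Lemma~\ref{lemtrace}. Let
\[
\norm{b}_\tau^2=\tau(b^*b)=\E\norm{b\chi_0}_2^2=\norm{b^*}_\tau^2,\qquad \cM_2=\{b\in\cM;\ \norm{b}_\tau<\infty\},
\]
and let $\cK$ be the Hilbert space completion of $\cM_2$. The automorphisms $\alpha_t(b)=\e^{itH}b\e^{-itH}$ preserve $\tau$ and define a strongly continuous unitary group on $\cK$. For $\nu\in\R$ and $t\ne0$ we set
\[
b^\nu_t=\frac1t\int_0^t\e^{-i\nu s}\alpha_s(b)\,\di s .
\]
We omit the superscript when $\nu=0$.

We will use Yeadon's maximal inequality \cite[Theorem~1]{Ye}, in the following form. If $\alpha$ is a $\tau$-preserving automorphism of $\cM$, $0\le h\in\cM$ with $\tau(h)<\infty$, and $\lambda>0$, then there is a projection $e\in\cM$ such that, with an absolute constant $C$,
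\beq\label{yeadon}
\tau(1-e)\le C\frac{\tau(h)}\lambda\qquad\text{and}\qquad
\sup_{m\in\N}\Big\|e\Big(\frac1m\sum_{k=0}^{m-1}\alpha^k(h)\Big)e\Big\|\le\lambda .
\eeq

\begin{lemma}\label{lemaverage}
Let $b\in\cM_2$ and $\nu\in\R$. Let $\bar b^\nu$ be the orthogonal projection of $b$ onto $\{c\in\cK;\ \alpha_s(c)=\e^{i\nu s}c\text{ for all }s\}$. Then $\bar b^\nu\in\cM_2$, and with probability one $b^\nu_t\to\bar b^\nu$ strongly, both as $t\to+\infty$ and as $t\to-\infty$.
\end{lemma}

\begin{proof}
By von Neumann's ergodic theorem, $b^\nu_t\to\bar b^\nu$ in $\cK$ as $t\to\pm\infty$. Along a suitable sequence of times, $b^\nu_t\chi_y$ converges almost surely in Hilbert--Schmidt norm for every $y$. Since $\norm{b^\nu_t}\le\norm b$, we get $\bar b^\nu\in\cM_2$.

Let $c=b-\bar b^\nu$. Fix $T\neq0$ and put $\eps=\norm{c^\nu_T}_\tau$. The operator $c^\nu_{mT}$ is the average of $\e^{-i\nu kT}\alpha_{kT}(c^\nu_T)$ over $0\le k<m$. Hence
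\[
(c^\nu_{mT})^*c^\nu_{mT}\le\frac1m\sum_{k=0}^{m-1}\alpha_{kT}\big((c^\nu_T)^*c^\nu_T\big).
\]
If $\eps>0$, \eqref{yeadon} with $\lambda=\eps$ gives a projection $e$ with $\tau(1-e)\le C\eps$ and $\norm{c^\nu_{mT}e}^2\le\eps$ for all $m$. If $\eps=0$ we take $e=1$. We also have $\|c^\nu_t-c^\nu_{mT}\|\le2\norm c/m$ for $t$ between $mT$ and $(m+1)T$. Therefore, almost surely,
\[
\limsup_{t/T\to+\infty}\norm{c^\nu_t\chi_0}\le\eps^{1/2}+\norm c\,\norm{(1-e)\chi_0}_2,\qquad \E\norm{(1-e)\chi_0}_2^2\le C\eps .
\]
Since $\eps\to0$ as $T\to\pm\infty$, we conclude that $\norm{c^\nu_t\chi_0}\to0$ almost surely as $t\to\pm\infty$. By covariance the same holds with $\chi_y$ in place of $\chi_0$, and strong convergence follows.
\end{proof}

Let $V\mapsto k_V$ be a bounded measurable map from $\cV$ to the Hilbert--Schmidt operators. Suppose that, for some $r$, we have $k_V=\chi_{\Lambda_r}k_V\chi_0$ and $k_V$ depends only on the restriction of $V$ to $\Lambda_r$. Then $b_V=\sum_{y\in\Z^d}U_yk_{V(\cdot+y)}U_y^*$ is defined for every $V\in\cV$, it belongs to $\cM_2$, and $b_V\chi_0=k_V$.

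\begin{definition}\label{deflocal}
A \emph{local observable} is a linear combination of observables of this form and of their adjoints. Given a local observable $b$ and $\nu\in\R$, a potential $V\in\cV$ is \emph{$(b,\nu)$-regular} if $b^\nu_t$, computed at $V$, has the same strong limit $\bar b^\nu_V$ as $t\to+\infty$ and as $t\to-\infty$.
\end{definition}

The map $b\mapsto b\chi_0$ is an isometry from $\cM_2$ into the square integrable functions of $V$ with values in the Hilbert--Schmidt operators from $\chi_0\L^2$ to $\L^2$. The maps $k$ above are dense in the latter space. Hence the local observables are dense in $\cK$. If $b$ is local and $W$ has compact support, then $b_{V+W}-b_V$ is a finite sum of Hilbert--Schmidt operators, so it is compact.

Almost every $V$ is $(b,\nu)$-regular, by Lemma~\ref{lemaverage}. For such $V$ we have $\alpha_s(\bar b^\nu_V)=\e^{i\nu s}\bar b^\nu_V$, and hence
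\beq\label{shift}
\chi_{J+\nu}(H)\,\bar b^\nu_V=\bar b^\nu_V\,\chi_J(H)\quad\text{for all Borel sets $J$},\qquad \Pac\bar b^\nu_V=\bar b^\nu_V\Pac .
\eeq

\section{Scattering by inserted impurities}\label{sectscat}

In this section $V$ and $V+W$ are fixed elements of $\cV$, with $W$ bounded and compactly supported. We set $H'=H+W$, and primes refer to $H'$.

\subsection{The scattering operator}

We need two results from trace class scattering theory. Their hypotheses follow from Lemma~\ref{lemtrace}.

First, if $G$ is Hilbert--Schmidt, then $G(H-E-i\eta)^{-1}G^*$ converges in Hilbert--Schmidt norm as $\eta\downarrow0$ for a.e.\ $E$ \cite[Section~6.1]{Ya}. Taking $G=w\chi_I(H)$ for large intervals $I$, we see that
\beq\label{boundary}
wR_Ew:=\lim_{\eta\downarrow0}w(H-E-i\eta)^{-1}w
\eeq
exists in norm for a.e.\ $E$. We regard $R_E$ as a map from compactly supported $\L^2$-functions to $w^{-1}\L^2$. It satisfies $(-\Delta+V-E)R_Ef=f$ in the sense of distributions.

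Second, $H$ and $H'$ have the same domain and $\chi_I(H')W\chi_I(H)$ is trace class for every bounded $I$. By Birman's theorem \cite[Theorem~XI.10]{RS3}, the wave operators
\[
\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}\e^{itH'}\e^{-itH}\Pac
\]
exist and map $\Hac$ unitarily onto $\Hac'$. The scattering operator $S_W=\Omega_+^*\Omega_-$ is unitary on $\Hac$ and commutes with $H$.

Let $\psi\in\Hac$. The $\L^2$-valued measure $J\mapsto w\chi_J(H)\psi$ is absolutely continuous. It has finite variation on each bounded interval $I$, since for any partition $\{J_k\}$ of $I$ we have $\sum_k\norm{w\chi_{J_k}(H)\psi}\le\norm{w\chi_I(H)}_2\norm\psi$. So it has a density:
\beq\label{density}
w\chi_J(H)\psi=\int_Jw\Psi(E)\,\di E\quad\text{for bounded $J$},\qquad\Psi(E)\in w^{-1}\L^2 .
\eeq
Testing against a countable dense set of functions in $C_c^\infty$ shows that $(-\Delta+V-E)\Psi(E)=0$ for a.e.\ $E$. By elliptic regularity, $\Psi(E)\in W^{2,p}_\loc\subset C^1$ for large $p$. We call $\Psi$ the \emph{eigenfunction expansion} of $\psi$, and write $\Phi$ for that of $\vphi$.

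The next lemma is the usual stationary formula. We include the short proof.

\begin{lemma}\label{lemstationary}
Let $\vphi,\psi\in\Hac$ and set $\Psi_W(E)=\Psi(E)-R'_EW\Psi(E)$. Then
\beq\label{LS}
\Psi_W(E)+R_EW\Psi_W(E)=\Psi(E)\quad\text{for a.e.\ $E$},
\eeq
and the absolutely continuous measure $J\mapsto\scal{\vphi,(S_W-1)\chi_J(H)\psi}$ has the density $-2\pi i\scal{\Phi(E),W\Psi_W(E)}$.
\end{lemma}

\begin{proof}
Equation \eqref{LS} is the resolvent identity. Let $J$ be a bounded Borel set on which $R'_E$ exists and on which $\norm{w\Phi(E)}$, $\norm{w\Psi(E)}$ and $\sup_{0<\eta\le1}\|w(H'-E-i\eta)^{-1}w\|$ are bounded. Countably many such sets cover almost all of $\R$. Put $\psi_J=\chi_J(H)\psi$ and $\vphi_J=\chi_J(H)\vphi$. Writing $\Omega_-$ as an Abel limit, we have
\begin{align*}
\Omega_-\psi_J&=\psi_J-\lim_{\eta\downarrow0}i\int_{-\infty}^0\e^{\eta t}\e^{itH'}W\e^{-itH}\psi_J\,\di t\\
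&=\psi_J-\lim_{\eta\downarrow0}\int_J(H'-E-i\eta)^{-1}W\Psi(E)\,\di E .
\end{align*}
By dominated convergence, $w\Omega_-\psi_J=\int_Jw\Psi_W(E)\,\di E$. The same holds for all Borel subsets of $J$. By the intertwining property,
\[
w\e^{-itH'}\Omega_-\psi_J=\int_J\e^{-itE}w\Psi_W(E)\,\di E.
\]
The function $\scal{\e^{-itH}\vphi_J,\e^{-itH'}\Omega_-\psi_J}$ tends to $\scal{\vphi_J,\psi_J}$ as $t\to-\infty$ and to $\scal{\vphi_J,S_W\psi_J}$ as $t\to+\infty$. Integrating its derivative and using Plancherel's theorem, we get
\begin{align*}
\scal{\vphi,(S_W-1)\psi_J}&=-i\int_\R\scal{\e^{-itH}\vphi_J,W\e^{-itH'}\Omega_-\psi_J}\,\di t\\
&=-2\pi i\int_J\scal{\Phi(E),W\Psi_W(E)}\,\di E .\qedhere
\end{align*}
\end{proof}

\subsection{Time averages commute with scattering}

\begin{lemma}\label{lemcommute}
Let $b$ be a local observable and $\nu\in\R$. If $V$ and $V+W$ are both $(b,\nu)$-regular, then $S_W\bar b^\nu_V=\bar b^\nu_VS_W$ on $\Hac$.
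\end{lemma}

\begin{proof}
Let $\vphi,\psi\in\Hac$. As $s\to\pm\infty$ we have $\e^{-isH'}\Omega_\pm\psi-\e^{-isH}\psi\to0$ in norm and $\e^{-isH}\psi\to0$ weakly, and likewise for $\vphi$. Since $b_{V+W}-b_V$ is compact,
\[
\scal{\e^{-isH'}\Omega_\pm\vphi,\,b_{V+W}\,\e^{-isH'}\Omega_\pm\psi}-\scal{\e^{-isH}\vphi,\,b_V\,\e^{-isH}\psi}\to0\quad\text{as $s\to\pm\infty$}.
\]
Multiply by $\e^{-i\nu s}$ and average over positive times for $\Omega_+$, over negative times for $\Omega_-$. By regularity, both averages give the same operators:
\[
\Omega_+^*\,\bar b^\nu_{V+W}\,\Omega_+=\bar b^\nu_V=\Omega_-^*\,\bar b^\nu_{V+W}\,\Omega_-\quad\text{on $\Hac$}.
\]
By \eqref{shift}, the subspace $\Hac'=\Ran\Omega_\pm$ reduces $\bar b^\nu_{V+W}$. Hence
\[
S_W\bar b^\nu_V=\Omega_+^*\,\bar b^\nu_{V+W}\,\Omega_-=\bar b^\nu_VS_W .\qedhere
\]
\end{proof}

\section{Irreducibility of the scattering}\label{sectirr}

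This section is deterministic. We fix $V\in\cV$ and show that a linear relation between scattering amplitudes, if valid for all finite configurations of impurities, forces a pointwise relation between generalized eigenfunctions.

\begin{proposition}\label{propirr}
For $i=1,\dots,\ell$, let $E_i$ be an energy at which the limit \eqref{boundary} exists, and let $\Phi_i,\Psi_i\in w^{-1}\L^2$ solve $(-\Delta+V-E_i)f=0$. Suppose that for every $n\in\N$ there is a dense set of $\bzeta\in\R^{dn}$ with the following property: for $W=W_{\bzeta}$ there are $\Psi_{i,W}\in\L^2_\loc$ such that
\beq\label{hypirr}
\Psi_{i,W}+R_{E_i}W\Psi_{i,W}=\Psi_i\quad\text{for all $i$},\qquad\text{and}\qquad\sum_{i=1}^\ell\scal{\Phi_i,W\Psi_{i,W}}=0 .
\eeq
Then $\sum_{i=1}^\ell\overline{\Phi_i(x)}\,\Psi_i(x)=0$ for all $x\in\R^d$.
\end{proposition}

The proof requires three lemmas. Recall that $R_0=(H+1)^{-1}$.

\begin{lemma}\label{lemcompact}
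Let $E$ be an energy at which \eqref{boundary} exists, and let $\kappa\in C_c^\infty(\R^d)$ be real. There is a compact operator $\cC$ on $\L^2(\R^d)$ such that
\beq\label{RC}
\kappa(R_E-R_0)\kappa=R_0^{1/2}\,\cC\,R_0^{1/2}.
\eeq
\end{lemma}

\begin{proof}
Let $L=R_0^{-1/2}\kappa R_0w^{-1}$. Since $[H,\kappa]f=(\Delta\kappa)f-2\nabla\cdot(f\nabla\kappa)$, we have
\[
L=R_0^{1/2}\kappa w^{-1}+R_0^{1/2}(\Delta\kappa)R_0w^{-1}-2(R_0^{1/2}\nabla)\cdot(\nabla\kappa)R_0w^{-1}.
\]
The operator $R_0^{1/2}\nabla$ is bounded. If $\kappa_1$ is bounded with compact support, then $R_0^{1/2}\kappa_1$ is compact by Rellich's theorem. So is $\kappa_1R_0w^{-1}$, by Rellich's theorem and the exponential decay of the kernel of $R_0$. Thus $L$ is compact. We now let $z\to E+i0$ in
\[
(H-z)^{-1}=R_0+(z+1)R_0^2+(z+1)^2R_0(H-z)^{-1}R_0,
\]
and obtain \eqref{RC} with $\cC=L\big((E+1)w^2+(E+1)^2wR_Ew\big)L^*$.
\end{proof}

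\subsection{From integer couplings to the Born series}

For bounded complex functions $f,g$ with compact support we define the bilinear form
\[
q(f,g)=\sum_{i=1}^\ell\int\overline{\Phi_i}\,f\,R_{E_i}(g\Psi_i)\,\di x .
\]
Let $\cS=\{u*m;\ m\in C_c^\infty(\R^d;\C)\}$.

\begin{lemma}\label{lemborn}
Under the hypotheses of Proposition~\ref{propirr}, we have $q(f,g)+q(g,f)=0$ for all $f,g\in\cS$.
\end{lemma}

\begin{proof}
Fix $r>0$ and consider configurations $\bzeta$ with all $\abs{\zeta_j}<r$. Let $\kappa\in C_c^\infty$ be real and equal to $1$ on a ball $D$ that contains the supports of all these $W_{\bzeta}$. We work in $\L^2(\R^d)\otimes\C^\ell$. Let $\cC=\bigoplus_i\cC_i$, where $\cC_i$ is given by Lemma~\ref{lemcompact} at $E_i$, and set
\[
\xi=\big(R_0^{-1/2}\kappa\Psi_i\big)_i,\qquad\xi'=\big(R_0^{-1/2}\kappa\Phi_i\big)_i,\qquad\widehat W=R_0^{1/2}WR_0^{1/2}.
\]
The vectors are well defined because $\kappa\Psi_i,\kappa\Phi_i\in Q(H)$.

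Suppose \eqref{hypirr} holds for $W=W_{\bzeta}$, and put
\[
\tilde\xi=\xi-(1+\cC)\big(R_0^{1/2}W\Psi_{i,W}\big)_i .
\]
By \eqref{RC}, the $i$-th component of $R_0^{1/2}\tilde\xi$ agrees on $D$ with $\Psi_i-R_{E_i}W\Psi_{i,W}=\Psi_{i,W}$. Hence $(R_0^{1/2}W\Psi_{i,W})_i=\widehat W\tilde\xi$, and \eqref{hypirr} gives
\[
\tilde\xi+(1+\cC)\widehat W\tilde\xi=\xi,\qquad\scal{\xi',\widehat W\tilde\xi}=0 .
\]
Since $\widehat W\ge0$, the operator $Z_W=\widehat W(1+\widehat W)^{-1}$ is a contraction. In terms of $\xi''=(1+\widehat W)\tilde\xi$ the last two equations read
\beq\label{Zeq}
(1+\cC Z_W)\xi''=\xi,\qquad\scal{\xi',Z_W\xi''}=0 .
\eeq

Write $\cC=\cC'+A_1A_2$, where $\norm{\cC'}\le\frac12$, $A_2$ is a bounded map into some $\C^N$, and $A_1$ is a map from $\C^N$. For an operator $Z$ with $\norm Z<2$, let
\[
Y=(1+\cC'Z)^{-1},\qquad \delta(Z)=\det(1+A_2ZYA_1).
\]
If $\delta(Z)\ne0$, then $1+\cC Z$ is invertible, with
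\[
(1+\cC Z)^{-1}=Y\left(1-A_1(1+A_2ZYA_1)^{-1}A_2ZY\right).
\]
Define $F(Z)=\delta(Z)^2\scal{\xi',Z(1+\cC Z)^{-1}\xi}$ if $\delta(Z)\ne0$, and $F(Z)=0$ otherwise. By Cramer's rule, $F$ is holomorphic on $\{\norm Z<2\}$ and bounded on $\{\norm Z\le1\}$.

By \eqref{Zeq}, $F(Z_{W_{\bzeta}})=0$ for a dense set of $\bzeta$. The map $\bzeta\mapsto W_{\bzeta}$ is continuous in $\L^p$ for every $p<\infty$, so $\bzeta\mapsto\widehat{W}_{\bzeta}$ is norm continuous by the Sobolev inequality. Hence $F(Z_{W_{\bzeta}})=0$ for all $n$ and all $\bzeta$ with $\abs{\zeta_j}<r$, including those with coinciding points.

Fix such a $W=W_{\bzeta}$. For $\operatorname{Re}\lambda>0$ the operator $Z_{\lambda W}=\lambda\widehat W(1+\lambda\widehat W)^{-1}$ is a contraction depending holomorphically on $\lambda$. Thus $\lambda\mapsto F(Z_{\lambda W})$ is bounded and holomorphic in the right half plane. It vanishes at every $\lambda\in\N$, because $\lambda W$ is then again a sum of impurity potentials. The zeros $\lambda_k$ of a nonzero bounded holomorphic function in this half plane satisfy the Blaschke condition $\sum_k\operatorname{Re}\lambda_k/(1+\abs{\lambda_k}^2)<\infty$, and the positive integers do not. So the function vanishes identically. Since $\delta(0)=1$, for small $\lambda>0$ we obtain
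\[
0=\scal{\xi',Z_{\lambda W}(1+\cC Z_{\lambda W})^{-1}\xi}
=\scal{\xi',\lambda\widehat W\big(1+\lambda(1+\cC)\widehat W\big)^{-1}\xi}.
\]
By \eqref{RC}, the coefficient of $\lambda^2$ on the right is $-\scal{\xi',\widehat W(1+\cC)\widehat W\xi}=-q(W,W)$.

Since $r$ is arbitrary, $q(W,W)=0$ for $W=u_\zeta$ and for $W=u_\zeta+u_{\zeta'}$, for all $\zeta,\zeta'\in\R^d$. Hence $q(u_\zeta,u_{\zeta'})+q(u_{\zeta'},u_\zeta)=0$. The lemma follows on integrating against $m(\zeta)m'(\zeta')$ with $m,m'\in C_c^\infty$.
\end{proof}

\subsection{The high frequency limit}

We use the inner product $\scal{f,(1-\Delta)^{-1}g}$ on the Sobolev space $\mathrm H^{-1}(\R^d)$.

\begin{lemma}\label{lemdefect}
Let $(f_n)$ be smooth functions, supported in a fixed compact set $K$ and orthonormal in $\mathrm H^{-1}$. Let $p_n=(1-\Delta)^{-1}f_n$, and suppose that $\abs{\nabla p_n}^2\di x$ converges vaguely to a measure $\sigma$. Then $\sigma$ is a probability measure supported in $K$. Moreover, if \eqref{boundary} exists at $E$ and $a,c\in C^1(\R^d)$, then
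\beq\label{defect}
\lim_{n\to\infty}\int c\,\overline{f_n}\,R_E(af_n)\,\di x=\lim_{n\to\infty}\int c\,f_n\,R_E(a\overline{f_n})\,\di x=\int ac\,\di\sigma .
\eeq
\end{lemma}

\begin{proof}
The $p_n$ are orthonormal in $\mathrm H^1$, so $p_n\to0$ weakly in $\mathrm H^1$ and strongly in $\L^2_\loc$. For $\gamma\in C^1_c$ we therefore have
\beq\label{defect1}
\int\gamma\,p_n\overline{f_n}=\int\left(\nabla(\gamma p_n)\cdot\nabla\overline{p_n}+\gamma\abs{p_n}^2\right)\longrightarrow\int\gamma\,\di\sigma .
\eeq
Taking $\gamma$ equal to $0$ on $K$, and then equal to $1$ on $K$, proves the first assertion.

Let $y_n=R_E(af_n)$. We have $af_n\to0$ weakly in $\mathrm H^{-1}$, and $R_0^{1/2}$ is bounded from $\mathrm H^{-1}$ to $\L^2$ and from $\L^2$ to $\mathrm H^1$. By Lemma~\ref{lemcompact}, $y_n\to0$ weakly in $\mathrm H^1_\loc$, and hence strongly in $\L^2_\loc$. Using the equations for $y_n$ and $p_n$, we compute
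\[
-\Delta(y_n-ap_n)=(E-V)y_n+ap_n+\nabla a\cdot\nabla p_n+\nabla\cdot(p_n\nabla a).
\]
Each term on the right tends to $0$ in $\mathrm H^{-1}_\loc$. For the third term this holds because it tends to $0$ weakly in $\L^2_\loc$. Since also $y_n-ap_n\to0$ in $\L^2_\loc$, the interior elliptic estimate gives $y_n-ap_n\to0$ in $\mathrm H^1_\loc$.

The functions $c\overline{f_n}$ are bounded in $\mathrm H^{-1}$ and supported in $K$. Hence $\int c\overline{f_n}y_n=\int ac\,p_n\overline{f_n}+o(1)$, and the first limit in \eqref{defect} follows from \eqref{defect1}. The second is the first one applied to $(\overline{f_n})$, which has the same measure $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propirr}]
Let $G=\sum_i\overline{\Phi_i}\Psi_i$. This function is continuous and $w^2G\in\L^1$, so it is a tempered distribution.

Fix $k\in\R^d$, let $e_k(x)=\e^{ik\cdot x}$, and set $h=u*(e_{-k}u)$. The Fourier transform of $h$ is a product of two nonzero entire functions, so it is nonzero almost everywhere. Hence the space $\{h*m;\ m\in C_c^\infty(\Lambda_1)\}$ is infinite dimensional. Choose in it a sequence $f_n=h*m_n$ that is orthonormal in $\mathrm H^{-1}$. After passing to a subsequence, it satisfies the hypotheses of Lemma~\ref{lemdefect}. The point of this choice is that both
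\[
\overline{f_n}=u*(e_ku)*\overline{m_n}\qquad\text{and}\qquad e_kf_n=u*(e_ku)*(e_km_n)
\]
belong to $\cS$. The same is true with $f_n$ replaced by any translate $U_yf_n$, $y\in\R^d$. By Lemmas~\ref{lemborn} and \ref{lemdefect},
\[
0=\lim_{n\to\infty}\Big(q\big(\overline{U_yf_n},e_kU_yf_n\big)+q\big(e_kU_yf_n,\overline{U_yf_n}\big)\Big)=2\int(e_kG)(x+y)\,\di\sigma(x)
\]
for all $y\in\R^d$.

Thus the convolution of $e_kG$ with a compactly supported probability measure vanishes. The Fourier transform of that measure is smooth and does not vanish near the origin. Hence $\widehat{e_kG}$ vanishes near the origin, i.e., $\widehat G$ vanishes near $-k$. Since $k$ is arbitrary, $G=0$.
\end{proof}

\section{The singular spectrum}\label{sectsing}

The next proposition uses only the translation invariance of $\P$.

\begin{proposition}\label{propsing}
Let $I$ be a bounded interval and $P=\chi_I(H)(1-\Pac)$. For every $\delta>0$,
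\[
\lim_{t\to+\infty}\E\norm{\chi_{\{\abs{x}_\infty\ge\delta t\}}\e^{-itH}P\chi_0}_2^2=0 .
\]
\end{proposition}

Let $K_y=(\chi_yP,\chi_y\nabla P)$, an operator from $\L^2$ to $\L^2\otimes\C^{d+1}$. By Lemma~\ref{lemtrace}, $\norm{K_y}_1\le C$. For $t>0$ we define
\beq\label{rt}
r_t(y)=\inf_Q\Big\{\frac{\rank Q}t+\sup_{0\le s\le t}\norm{K_y\e^{-isH}(1-Q)}_1\Big\},
\eeq
where $Q$ runs over the orthogonal projections of finite rank. The infimum can be restricted to a fixed countable family of projections, so $r_t(y)$ is measurable. Its law does not depend on $y$.

\begin{lemma}\label{lemrank}
$\lim_{t\to\infty}\E\,r_t(0)=0$.
\end{lemma}

\begin{proof}
Taking $Q=0$ shows that $r_t(0)\le C$. So it suffices to prove that $r_t(0)\to0$ for each $V$.

Let $\eps>0$. The operator $K_0$ is trace class and vanishes on $\Hac$. By its singular value decomposition and the inner regularity of spectral measures, there are a compact set $F\subset\R$ of Lebesgue measure zero and an operator $K'=\sum_{j=1}^N\scal{\phi_j,\cdot\,}\,\phi_j'$ such that
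\[
\norm{K_0-K'}_1\le\eps,\qquad \phi_j=\chi_F(H)\phi_j,\qquad\sum_j\norm{\phi_j}\|\phi'_j\|\le C .
\]

Divide $\R$ into intervals of length $\eps/t$, and keep those that meet $F$. Their union lies in the $\eps/t$-neighborhood of $F$, whose measure tends to $0$. So their number is $o(t)$. Let $Q$ be the projection onto the span of the vectors $\chi_J(H)\phi_j$, where $1\le j\le N$ and $J$ is one of the intervals kept. Then $\rank Q=o(t)$.

For $0\le s\le t$ the function $E\mapsto\e^{isE}$ varies by at most $\eps$ on each $J$. Hence $\norm{(1-Q)\e^{isH}\phi_j}\le\eps\norm{\phi_j}$. It follows that $\limsup_{t\to\infty}r_t(0)\le(1+C)\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propsing}]
Let $L=\delta t$, with $t$ large. Choose a smooth function $0\le\theta\le1$, equal to $1$ on $\Lambda_L$ and supported in $\Lambda_{L+2}$, with first and second derivatives bounded uniformly in $L$. Consider
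\[
M=\left(\e^{itH}\theta\e^{-itH}-\theta\right)P=\int_0^t\e^{isH}\,i[H,\theta]P\,\e^{-isH}\,\di s .
\]
The first expression shows that $\norm M\le1$. By \eqref{commutator},
\[
i[H,\theta]P=\sum_{y\in\Gamma}B_yK_y,\qquad\norm{B_y}\le C,
\]
where $\Gamma$ consists of the centers of the unit boxes that meet $\supp\nabla\theta$. Note that $\#\Gamma\le CL^{d-1}$.

Given finite rank projections $Q_y$, $y\in\Gamma$, let $Q$ be the projection onto the sum of their ranges. Then $1-Q=(1-Q_y)(1-Q)$ for each $y$. Since $\norm M\le1$,
\begin{align*}
\norm M_2^2&=\norm{MQ}_2^2+\norm{M(1-Q)}_2^2\le\rank Q+\norm{M(1-Q)}_1\\
&\le\sum_{y\in\Gamma}\Big(\rank Q_y+Ct\sup_{0\le s\le t}\norm{K_y\e^{-isH}(1-Q_y)}_1\Big).
\end{align*}
Optimizing over the $Q_y$ and taking expectations, we get
\beq\label{Mbound}
\E\norm M_2^2\le CtL^{d-1}\,\E\,r_t(0).
\eeq

We have $(1-\theta)\e^{-itH}P=\e^{-itH}\big((1-\theta)P-M\big)$. Let $y\in\Z^d\cap\Lambda_{L/2}$. Then $1-\theta=1$ where $\abs{x-y}_\infty\ge L$, and $1-\theta=0$ where $\abs{x-y}_\infty<L/4$. Hence
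\[
\norm{\chi_{\{\abs{x-y}_\infty\ge L\}}\e^{-itH}P\chi_y}_2^2\le2\norm{M\chi_y}_2^2+2\norm{\chi_{\{\abs{x-y}_\infty\ge L/4\}}P\chi_y}_2^2 .
\]
We take expectations and average over these $y$, of which there are at least $cL^d$. By translation invariance and \eqref{Mbound},
\[
\E\norm{\chi_{\{\abs{x}_\infty\ge L\}}\e^{-itH}P\chi_0}_2^2\le\frac C\delta\,\E\,r_t(0)+2\,\E\norm{\chi_{\{\abs{x}_\infty\ge L/4\}}P\chi_0}_2^2 .
\]
The first term on the right tends to $0$ by Lemma~\ref{lemrank}. The second tends to $0$ by Lemma~\ref{lemtrace} and dominated convergence.
\end{proof}

\section{The proofs of Theorems~\ref{thmballistic}, \ref{thmergodic} and \ref{thmlattice}}\label{sectEND}

Fix a local observable $b$ and $\nu\in\R$. By Lemmas~\ref{leminsert}, \ref{lemaverage} and \ref{lemcommute}, almost every $V$ has the following property.
\begin{itemize}
\item[$(*)$] For each $n$ there is a countable dense set of $\bzeta\in\R^{dn}$ such that $S_{W_{\bzeta}}$ commutes with $\bar b^\nu_V$ on $\Hac$.
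\end{itemize}
Since these sets are countable, one null set of energies can be discarded for all of their elements at once.

\subsection{Ergodicity and weak mixing}

\begin{proof}[Proof of Theorem~\ref{thmergodic}(i)]
Let $b$ be a self-adjoint local observable and $c\in\R$. Set
\[
\Pi_1=\chi_{(c,\infty)}(\bar b)\Pac,\qquad\Pi_2=\Pac-\Pi_1 .
\]
These are projections in $\cM$ that commute with $H$. We claim that
\beq\label{central}
\Pi_1=\chi_\cA(H)\Pac\quad\text{almost surely, for a nonrandom Borel set $\cA$}.
\eeq

Fix $V$ with property $(*)$ for $\nu=0$, and let $\psi\in\Ran\Pi_1$, $\vphi\in\Ran\Pi_2$. For $W=W_{\bzeta}$ as in $(*)$, the operator $S_W$ commutes with $\Pi_1$. Hence $\scal{\vphi,(S_W-1)\chi_J(H)\psi}=0$ for all $J$. By Lemma~\ref{lemstationary}, for a.e.\ $E$ the hypotheses of Proposition~\ref{propirr} hold with $\ell=1$. Thus
\beq\label{product}
\overline{\Phi(E)}\,\Psi(E)\equiv0\quad\text{for a.e.\ $E$}.
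\eeq
Both factors are continuous. A solution of the Schr\"odinger equation with a locally bounded potential that vanishes on an open set vanishes identically \cite[Theorem~XIII.63]{RS4}. Therefore
\beq\label{dichotomy}
\text{for a.e.\ $E$, either $\Phi(E)=0$ or $\Psi(E)=0$}.
\eeq

Apply this to countable dense sets $\{\psi_j\}\subset\Ran\Pi_1$ and $\{\vphi_j\}\subset\Ran\Pi_2$. Let $\cA_V$ be the set of energies at which some $\Psi_j(E)$ is nonzero. By \eqref{density} and \eqref{dichotomy}, we have $\chi_{\R\setminus\cA_V}(H)\Pi_1=0$ and $\chi_{\cA_V}(H)\Pi_2=0$. So the absolutely continuous measures $J\mapsto\norm{w\chi_J(H)\Pi_i}_2^2$, $i=1,2$, are mutually singular.

Let $\gamma_i(V,E)$ be the upper symmetric derivatives of these measures at $E$. They are jointly measurable, and $\gamma_1\gamma_2=0$ for a.e.\ $(V,E)$. Translates of $w$ are comparable to $w$, so the event $\{\gamma_1(\cdot,E)>0\}$ is translation invariant and has probability $0$ or $1$. Let $\cA$ be the set of $E$ for which it has probability $1$. Almost surely, $\gamma_1=0$ a.e.\ outside $\cA$ and $\gamma_2=0$ a.e.\ on $\cA$. This proves \eqref{central}.

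Let $\cZ$ be the closure in $\cK$ of $\{\beta(H)\Pac;\ \beta\in\L^\infty(\mu)\cap\L^2(\mu)\}$. It is isometric to $\L^2(\mu)$. By \eqref{central} and the spectral theorem for $\bar b$, we have $\bar b\Pac\in\cZ$ for every self-adjoint local $b$. The map $b\mapsto\bar b\Pac$ is a linear contraction on $\cK$, and local observables are dense. Hence $\bar b\Pac\in\cZ$ for all $b\in\cM_2$.

Finally, let $B\in\cM$, let $I$ be a bounded interval, and put $b=B\chi_I(H)\in\cM_2$. For bounded $J$ the element $\chi_J(H)\Pac\in\cK$ is invariant under $\alpha_t$, so it has the same inner product with $\bar b\Pac$ as with $b$. Comparing with \eqref{micro}, we get $\bar b\Pac=\beta_B(H)\chi_I(H)\Pac$. Lemma~\ref{lemaverage} now gives \eqref{ergodic} for $\psi\in\chi_I(H)\Hac$. The general case follows by letting $I\uparrow\R$, since the time averages are bounded by $\norm B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmergodic}(ii)]
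We first show that
\beq\label{nofreq}
\bar b^\nu\Pac=0\quad\text{for all $b\in\cM_2$ and $\nu\ne0$}.
\eeq
By density we may take $b$ local. Passing to adjoints and using \eqref{shift}, we may assume $\nu<0$. Let $A=\bar b^\nu$. The observable $A^*A$ commutes with $H$, so $A^*A\Pac=\beta(H)\Pac$ with $\beta\ge0$, by part (i).

Fix $V$ for which this and $(*)$ hold. Let $\psi\in\Hac$ be real valued, so that $\Psi(E)$ is real for a.e.\ $E$, and let $\vphi=A\psi\in\Hac$. By $(*)$ and \eqref{shift}, for $W=W_{\bzeta}$ as in $(*)$ we have
\[
\scal{\vphi,(S_W-1)\chi_{J+\nu}(H)\vphi}=\scal{\beta(H)\psi,(S_W-1)\chi_J(H)\psi}\quad\text{for all $J$}.
\]
We apply Lemma~\ref{lemstationary}, and then Proposition~\ref{propirr} with $\ell=2$ and energies $E+\nu$ and $E$. This gives
\[
\abs{\Phi(E+\nu)}^2\equiv\beta(E)\,\Psi(E)^2\quad\text{for a.e.\ $E$}.
\]

Suppose $\Phi(E+\nu)\ne0$ at such an energy. On some ball where this function does not vanish we can write $\Phi(E+\nu)=\beta(E)^{1/2}\Psi(E)\e^{i\vartheta}$, with $\vartheta$ real and in $W^{2,p}_\loc$. Insert this into the Schr\"odinger equation at energy $E+\nu$, divide by $\e^{i\vartheta}$, and take real parts. The result is $\abs{\nabla\vartheta}^2=\nu<0$, which is impossible. Thus $\vphi=0$. Real vectors span $\Hac$, so \eqref{nofreq} follows.

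Now let $I$ be a bounded interval, $P=\chi_I(H)\Pac$, and $b=P(B-\beta_B(H))P\in\cM_2$. By part (i) and \eqref{nofreq}, $b$ is orthogonal to all eigenvectors of the unitary group $\alpha_t$. If $g$ has compact support, then $c\mapsto\E\scal{g,cg}$ is a bounded linear functional on $\cK$. Hence $\E\scal{g,\alpha_t(b)g}$ is the Fourier transform of a finite measure without atoms. By Wiener's theorem its modulus tends to $0$ in Ces\`aro mean. This is \eqref{mixing} with $Pg$ in place of $\Pac g$. We conclude by letting $I\uparrow\R$ and approximating $g$ in $\L^2$; the errors are small uniformly in $t$.
\end{proof}

\subsection{Absence of ballistic transport}

\begin{proof}[Proof of Theorem~\ref{thmballistic}]
It suffices to treat the coordinate $x_1$. Let $I=[0,E_0]$ with $E_0\in\N$, and let $a=v\chi_I(H)$. Then $a\in\cM_2$ by Lemma~\ref{lemtrace}. We show that $\bar a=0$.

The operator $\bar a$ commutes with $H$ and satisfies $\bar a=\bar a\chi_I(H)$. It is therefore the time average of $\chi_I(H)v\chi_I(H)$, and so it is self-adjoint. By Theorem~\ref{thmergodic}(i), $\bar a\Pac=\beta(H)\Pac$ with $\beta$ real. Complex conjugation of functions commutes with $\beta(H)\Pac$. On the other hand, it transforms $a_t$ into $-a_{-t}$, and hence $\bar a$ into $-\bar a$. Thus $\bar a\Pac=0$.

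Next let $P=\chi_I(H)(1-\Pac)$. By Proposition~\ref{propsing} there are times $t_n\to\infty$ such that, almost surely,
\[
\norm{\chi_{\{\abs x_\infty\ge\delta t_n\}}\e^{-it_nH}P\chi_0}\to0\quad\text{for all rational $\delta>0$}.
\]
Let $\vphi\in\Ran(P\chi_0)$ and $g\in C_c^\infty$. By \eqref{position} and Lemma~\ref{lemaverage},
\[
\scal{\bar a\vphi,g}=\lim_{n\to\infty}\scal{a_{t_n}\vphi,g}=\lim_{n\to\infty}\scal{\e^{-it_nH}\vphi,\,t_n^{-1}x_1\e^{-it_nH}g}.
\]
The region $\abs x_\infty<\delta t_n$ contributes at most $\delta\norm\vphi\norm g$ to the last inner product. The contribution of its complement tends to $0$, because $\norm{t_n^{-1}x_1\e^{-it_nH}g}$ is bounded by \eqref{position}. Hence $\bar aP\chi_0=0$ almost surely. By covariance $\bar aP=0$, and so $\bar a=0$.

Thus, with probability one, $a_t\to0$ strongly as $\abs t\to\infty$, for every $E_0\in\N$. For $\psi$ as in \eqref{noballistic}, formula \eqref{position} gives
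\[
\frac1{\abs t}\norm{x_1\e^{-itH}\psi}\le\frac{\norm{x_1\psi}}{\abs t}+\norm{a_t\psi}+2\norm{H^{1/2}(1-\chi_I(H))\psi}.
\]
Letting $\abs t\to\infty$ and then $E_0\to\infty$ proves \eqref{noballistic}. If $\psi\in C_c^\infty$, then $\E\scal{\psi,H\psi}<\infty$, and convergence in expectation follows from \eqref{position} and dominated convergence.
\end{proof}

\subsection{The Anderson model}

\begin{proof}[Proof of Theorem~\ref{thmlattice}]
On the lattice, $\chi_y$ has rank one, $w$ is Hilbert--Schmidt, $\tau(1)=1$, and $v=i[H,x_1]$ is bounded. No energy cutoff and no sign condition on $V$ are needed. Lemmas~\ref{lemaverage}, \ref{lemstationary} and \ref{lemcommute} hold with the same proofs, for any real $W$ of finite support. So does Proposition~\ref{propsing}, with $I=\R$, $K_y=\chi_yP$ and $\theta=\chi_{\Lambda_L}$. Beyond these results, the proofs of Theorem~\ref{thmergodic}(i) and Theorem~\ref{thmballistic} used only \eqref{dichotomy}, which we now verify.

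Let $D\subset\Z^d$ consist of one or two sites. Resampling the potential on $D$ preserves its law. Since the single-site distribution is nondegenerate, for almost every $V$ there is a $W$ with $\supp W=D$ such that $V+W$ is $(b,0)$-regular. By \eqref{LS}, for a.e.\ $E$ we have $W\Psi_W=T\Psi$ on $D$, where $T$ is the inverse of the matrix $W^{-1}+\chi_DR_E\chi_D$ on $\ell^2(D)$. (The resolvent identity shows that $W-WR'_EW$ is such an inverse.) As before, Lemmas~\ref{lemstationary} and \ref{lemcommute} give
\beq\label{latticeT}
\sum_{x,y\in D}\overline{\Phi(E,x)}\,T(x,y)\,\Psi(E,y)=0\quad\text{for a.e.\ $E$}.
\eeq
With $D=\{x\}$ we get $\overline{\Phi(E,x)}\Psi(E,x)=0$ for all $x$.

Suppose that $\Phi(E,x)\ne0$ and $\Psi(E,y)\ne0$. Then $x\ne y$ and $\Psi(E,x)=\Phi(E,y)=0$. Now \eqref{latticeT} with $D=\{x,y\}$ gives $T(x,y)=0$, that is, $R_E(x,y)=0$.

This can happen only on a null set of energies. Indeed, $(H-z)^{-1}(x,y)$ is a linear combination of Herglotz functions of $z$, so its boundary values are nonzero almost everywhere unless it vanishes identically. It does not vanish identically: expanding in the hopping terms, we see that as $z\to i\infty$ it is asymptotic to $\pm z^{-\abs{x-y}_1-1}$ times the number of shortest paths from $x$ to $y$. This proves \eqref{dichotomy}.
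\end{proof}

\end{document}
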